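\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\langle D\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[$3D$ NLKG near the critical regularity]{Scattering for $3D$ NLKG at and near the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing Klein-Gordon equation on $\R^3$ with a power nonlinearity of degree $3\le p<5$. For radial data we prove global well-posedness and scattering in $H^s\times H^{s-1}$ down to and including the critical exponent, which is optimal. Without symmetry we prove the same for all $s>\frac12$ if $p=3$, and above a threshold $s_*(p)<1$ that is independent of the data if $3<p<5$. The nonradial results rest on a spacetime bound that is polynomial in the energy, and on a bilinear estimate that uses only the energy flux through null planes. We also obtain global well-posedness of the defocusing cubic wave equation for all $s>\frac12$, without symmetry.
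\end{abstract}

\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{NLKG}
\partial_{tt}u-\Delta u+u=-|u|^{p-1}u,\qquad 3\le p<5,
\end{equation}
for complex-valued functions on $\R\times\R^3$. We write $u[t]:=(u(t),\partial_tu(t))$ and take data $u[0]=(u_0,u_1)$ in $\cH^s:=H^s\times H^{s-1}$. Solutions are understood in the sense of the Duhamel formula, and
\[
K(t):=\begin{pmatrix}\cos(t\D)&\D^{-1}\sin(t\D)\\-\D\sin(t\D)&\cos(t\D)\end{pmatrix},\qquad \D:=(1-\Delta)^{\frac12},
\]
is the linear flow. The scaling of the massless equation singles out the exponent
\[
s_c:=\frac32-\frac2{p-1},
\]
and \eqref{NLKG} is locally well-posed in $\cH^s$ for $s\ge s_c$, as in \cite{LS}. The energy
\[
E(u(t)):=\int_{\R^3}\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac12|u|^2+\frac{|u|^{p+1}}{p+1}\,dx
\]
is conserved, and finite energy solutions are global and scatter \cite{MS,Br,GV,Na}.

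For $s<1$ the energy may be infinite. Global existence for some $s<1$ was obtained in \cite{MZF}. Roy \cite{Roy} proved scattering for radial data, $3<p<5$ and $s>s(p)$, where
\[
1-s(p)=(1-s_c)\min\Big(\frac{p-3}{p-2},\frac{5-p}{6-p}\Big).
\]
This covers at most half of the interval $(s_c,1)$. Kwon and Roy \cite{KR} treated nonradial data, with a threshold that depends on the size of the data and tends to $1$ at a tower-exponential rate as the size grows.

More is known for related equations. For the radial wave equation Dodson \cite{D2,D3} reached the critical space; see \cite{Xu} for global existence outside a ball. His proof of scattering uses hyperbolic coordinates and the conformal structure of the massless equation. The nonradial cubic wave equation is globally well-posed for $s\ge\frac34$ \cite{KPV,GP,BC} and for $s>\frac{13}{18}$ \cite{Roy2}, which is the lowest threshold known to us. Recently Su and Zhao \cite{SZ} proved scattering for the cubic Schr\"odinger equation on $\R^3$ for all $s>\frac12$. They expect global well-posedness in the same range for the cubic wave equation, and leave it open.

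Our main result is the following.

\begin{thm}\label{Main}
Let $3\le p<5$, $s<1$ and $u[0]\in\cH^s$. Assume one of the following:
\begin{enumerate}[\upshape(a)]
\item the data are radial and $s\ge s_c$;
\item $p=3$ and $s>s_c=\frac12$;
\item $3<p<5$ and $s>s_*(p)$, where $s_*(p)<1$ is defined in \eqref{sstar} and depends only on $p$.
\end{enumerate}
Then the solution of \eqref{NLKG} is global, it lies in $L^{2(p-1)}(\R\times\R^3)$, and there are $u_\pm\in\cH^s$ such that
\[
\lim_{t\to\pm\infty}\|u[t]-K(t)u_\pm\|_{\cH^s}=0 .
\]
\end{thm}

\begin{cor}\label{Wave}
The equation $\partial_{tt}u-\Delta u=-|u|^2u$ on $\R^3$ is globally well-posed in $\cH^s$ for $\frac12<s<1$.
\end{cor}

\begin{rem}\label{Sharp}
The range in {\upshape(a)} is optimal. If $0\le s<s_c$, then smooth radial data that are arbitrarily small in $\cH^s$ can produce solutions that are arbitrarily large in $\cH^s$ after an arbitrarily short time. See Section \ref{SecLin}.
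\end{rem}

\begin{rem}
One expects the conclusion for all data and all $s\ge s_c$. We do not prove this. For nonradial data the cases $p=3$, $s=\frac12$ and $3<p<5$, $s_c\le s\le s_*(p)$ remain open. We have not optimized $s_*(p)$ and do not claim that it is below $s(p)$.
\end{rem}

We fix some notation. Put
\[
F(v):=|v|^{p-1}v,\qquad G(v):=\frac{|v|^{p+1}}{p+1},\qquad \cL:=\partial_{tt}-\Delta+1,\qquad \vec z:=(z,\D^{-1}\partial_tz).
\]
For complex numbers, $a\cdot b:=\Re(\bar ab)$. The numbers $M,N$ are dyadic. The operator $P_{\le M}$ has symbol $\varphi(\xi/M)$, where $\varphi$ is a smooth radial cutoff equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We set $P_{>M}:=1-P_{\le M}$ and $P_M:=P_{\le M}-P_{\le M/2}$. A function has \emph{frequency at most} $M$ if its spatial Fourier transform is supported in $|\xi|\le M$. We abbreviate $L^q_tL^r_x$ to $L^qL^r$, and set
\[
W:=L^{2(p-1)}_{t,x},\qquad W_\sigma:=L^{\frac2\sigma}L^{\frac2{1-\sigma}},\qquad \cN_\sigma:=L^{\frac2{1+\sigma}}L^{\frac2{2-\sigma}}.
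\]
By H\"older's inequality,
\begin{equation}\label{Holder}
\||f|^{p-1}g\|_{\cN_\sigma}\le\|f\|_W^{p-1}\|g\|_{W_\sigma},\qquad0<\sigma<1 .
\end{equation}

We use the dispersive estimate \cite{GV}
\begin{equation}\label{Disp}
\|P_{\le M}e^{\pm it\D}f\|_{L^\infty}\lesssim M^3\langle t\rangle^{-\frac32}\|f\|_{L^1}
\end{equation}
and the next two propositions, which are standard and are discussed in Section \ref{SecLin}.

\begin{prop}[\textbf{``Strichartz estimates''}]\label{Str}
Let $2<q\le\infty$ and $2\le r<\infty$. Then $\|e^{\pm it\D}f\|_{L^qL^r}\lesssim\|f\|_{H^\sigma}$ in each of the following cases:
\begin{enumerate}[\upshape(i)]
\item $\frac1q+\frac1r\le\frac12$ and $\sigma=\frac32-\frac1q-\frac3r$;
\item $\frac2q+\frac3r\le\frac32$, $\frac1q+\frac3r\ge\frac12$ and $\sigma=1$ (we then call $(q,r)$ energy admissible);
\item $(q,r)=(p,\frac{4p}3)$, $\sigma=\frac32-\frac1q-\frac3r$, and $f=P_Mg$ with $g$ radial and $M\ge2$.
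\end{enumerate}
Moreover, let $\mathcal T$ be a Fourier multiplier followed by multiplication by a function of $(t,x)$. Suppose that $\|\mathcal Te^{\pm it\D}f\|_{L^qL^r(J)}\le B\|f\|_{H^\sigma}$ for all $f$, where $q\ge2$ and $0<\sigma\le1$. If $\cL z=Q+Q'$ on $J=[t_0,t_1]$, then
\begin{equation}\label{Transfer}
\|\mathcal T\vec z\|_{L^qL^r(J)}\lesssim B\big(\|z[t_0]\|_{\cH^\sigma}+\|Q\|_{\cN_\sigma(J)}+\|Q'\|_{L^1H^{\sigma-1}(J)}\big).
\end{equation}
The same holds within the class of radial functions.
\end{prop}

\begin{prop}[\textbf{``Local theory''}]\label{Local}
Let $s_c\le s<1$ and $u[0]\in\cH^s$. There is a unique maximal solution on $[0,T_+)$ that is continuous in $\cH^s$ and lies, locally in time, in $W\cap W_\sigma$ for $0<\sigma\le s$. It depends continuously on the data, and it is radial if the data are. If $\|u\|_{W([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters in $\cH^s$.
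\end{prop}

We now describe the proof. As in the Fourier truncation method \cite{Bo} and the $I$-method \cite{CKSTT}, we follow the energy $\cE$ of $v=P_{\le N}u$. In \cite{Roy} time is cut into intervals on which a spacetime norm of $v$ is small, and the energy increments are added. The number of intervals is a power of $\cE$, and this is what separates $s(p)$ from $s_c$. We instead treat $|v|^{p-1}$ as a potential acting on the high frequencies over the whole time interval. That Morawetz estimates make this possible for radial solutions is an idea of Dodson \cite{D1,D2,D3}. Here we move the pole in the Morawetz estimate away from the origin and get $\|v\|_{L^2L^\infty}^2\lesssim\cE\log N$. Since the dyadic pieces of the critical norm are square summable, there are values of $N$ for which the logarithm does no harm. This gives (a).

For (c) we bound the Strichartz norms of $v$ by a power of $\cE$. Induction on energy gives a bound of tower type; see \cite{Na} and the discussion in \cite{KR}. We use a one-dimensional interaction functional of div-curl type, in the spirit of \cite{PV,D4}, which becomes coercive once the stress-energy tensor is averaged in space and time. It yields long intervals on which $v$ is small, and we conclude as in \cite{DM}.

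For (b) we use that high frequency waves travel close to light rays. Thus only the size of $v$ on null planes matters, and there the energy flux controls $v$ and its transverse derivatives. The resulting bilinear estimate is in the tradition of \cite{Ta,KRT}, with angular caps as in \cite{BH}. It gives a recursion from lower to higher frequencies, which we start from the polynomial bound. This scheme parallels that of Su and Zhao \cite{SZ}, who also use weights with narrow Fourier support; the descent in frequency goes back to Dodson's long-time Strichartz estimates (see \cite{D1}). The recursion uses that $F$ is a polynomial, so it is limited to $p=3$.

\section{Proof of Theorem \ref{Main}}\label{SecMain}

We state the main propositions and deduce the theorem from them. By time reversal and Proposition \ref{Local} it suffices to bound $\|u\|_{W(J)}$ uniformly over $J=[0,T]\subset[0,T_+)$.

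We call $v$ \emph{regular} on $J$ if $v[\cdot]\in C(J,\cH^2)$ and $\cL v\in L^1L^2(J)$. For such $v$, with $h:=\cL v+F(v)$, the energy identity gives
\begin{equation}\label{EnId}
\sup_JE(v)^{\frac12}\le E(v(0))^{\frac12}+\|h\|_{L^1L^2(J)} .
\end{equation}
Given a large $N$ we put
\[
v:=P_{\le N}u,\qquad w:=P_{>N}u,\qquad h=F(v)-P_{\le N}F(u),
\]
and
\[
\Lambda(J):=\frac1N\int_J\|v(t)\|_{L^\infty}^{p-1}\,dt .
\]
This $v$ is regular. For $0<\sigma<s$ let
\begin{equation}\label{DefE}
\cE=\cE(N):=2+E(v(0))+N^{2(1-\sigma)}\|w[0]\|_{\cH^\sigma}^2 .
\end{equation}
We have $\|f\|_{L^{p+1}}^{p+1}\le\|f\|_{L^6}^2\|f\|_{L^{3(p-1)/2}}^{p-1}\lesssim\|f\|_{H^1}^2\|f\|_{H^{s_c}}^{p-1}$. Together with Plancherel's theorem and $\sigma<s<1$, this gives
\begin{equation}\label{Sum}
\sum_NN^{-2(1-s)}\cE(N)<\infty .
\end{equation}

\begin{prop}[\textbf{``High frequency bound''}]\label{High}
Let $\rho=2p$, or let $u$ be radial and $\rho=\frac{4p}3$. Assume that $\sigma_\rho:=\frac32-\frac1p-\frac3\rho<\sigma<s$. If $\eta>0$ is small enough, depending on $p$ and $\sigma$, and if
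\begin{gather}
\|w[0]\|_{\cH^{s_c}}\le\eta,\qquad \cE\le\eta^2N^{2(1-s_c)},\label{Data}\\
\sup_JE(v)\le4\cE,\qquad\Lambda(J)\le\eta,\label{Boot1}
\end{gather}
then $\|w\|_{W(J)}\lesssim\eta$ and $\|h\|_{L^1L^2(J)}\le\frac12\cE^{\frac12}$.
\end{prop}

\begin{prop}[\textbf{``Radial decay estimate''}]\label{Rad}
Let $u$ be radial. If $\sup_JE(v)\le4\cE$, $\|h\|_{L^1L^2(J)}\le\cE^{\frac12}$ and $\Lambda(J)\le1$, then
\[
\|v\|_{L^2L^\infty(J)}^2\lesssim\cE\log N .
\]
\end{prop}

In the next proposition $v$ and $\cE$ are arbitrary.

\begin{prop}[\textbf{``Polynomial bound''}]\label{Poly}
There is $A=A(p)\ge1$ with the following property. Let $\cE\ge2$ and let $v$ be regular on a compact interval $J$, with
\[
\sup_JE(v)\le\cE,\qquad\|\cL v+F(v)\|_{L^1L^2(J)}\le\cE^{\frac12}.
\]
Then $\|v\|_{L^qL^r(J)}\lesssim_{q,r}\cE^A$ for every energy admissible pair $(q,r)$.
\end{prop}

We define
\begin{equation}\label{sstar}
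s_*(p):=\max\Big(\frac{3p-5}{2p},\,1-\frac{5-p}{4A(p-1)}\Big)\in(s_c,1).
\end{equation}

\subsection*{Cases (a) and (c)}
In case (a) take $\rho=\frac{4p}3$. Then $0<\sigma_\rho=\frac32-\frac{13}{4p}<s_c$, and we fix $\sigma\in(\sigma_\rho,s_c)$. In case (c) take $\rho=2p$. Then $\sigma_\rho=\frac{3p-5}{2p}$, and we fix $\sigma\in(\sigma_\rho,s)$. Fix $\eta\le1$ as in Proposition \ref{High}. By \eqref{Sum}, the conditions \eqref{Data} hold for all large $N$.

Suppose that \eqref{Boot1} holds on $J$. Proposition \ref{High} and \eqref{EnId} give $\sup_JE(v)\le\frac94\cE$. We claim that $\Lambda(J)\le\eta/2$ for a suitable $N$ that does not depend on $J$.

\begin{itemize}
\item In case (a), Bernstein's inequality $\|v\|_{L^\infty}\lesssim(N\cE)^{\frac12}$ and Proposition \ref{Rad} give
\[
\Lambda(J)\lesssim N^{-\frac{5-p}2}\cE^{\frac{p-1}2}\log N=\big(N^{-2(1-s_c)}\cE\big)^{\frac{p-1}2}\log N .
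\]
Apply \eqref{Sum} with $s_c$ in place of $s$. Since the dyadic sum $\sum_{N\ge2}(\log N)^{-1}$ diverges,
\[
\liminf_{N\to\infty}N^{-2(1-s_c)}\cE(N)\log N=0 .
\]
As $p\ge3$, the claim follows.

\item In case (c) define $r<\infty$ by $\frac1{p-1}+\frac3r=\frac12$. The pair $(p-1,r)$ is energy admissible. Bernstein's inequality and Proposition \ref{Poly} give
\[
\Lambda(J)\lesssim N^{-1}\big(N^{\frac3r}\cE^A\big)^{p-1}=N^{-\frac{5-p}2}\cE^{A(p-1)}.
\]
This tends to zero as $N\to\infty$, by \eqref{Sum} and \eqref{sstar}.
\end{itemize}

By continuity in $T$, \eqref{Boot1} holds for all $T<T_+$. Hence $\|w\|_{W(J)}\lesssim\eta$. Also $\|F(v)\|_{L^1L^2}\le N\Lambda(J)\|v\|_{L^\infty L^2}$, so that
\begin{equation}\label{Crude}
\|\cL v\|_{L^1L^2(J)}\lesssim N\cE^{\frac12}.
\end{equation}
Proposition \ref{Str} now gives $\|v\|_{W(J)}\lesssim N\cE^{\frac12}$. This proves (a) and (c).

\subsection*{Case (b)}
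Here $p=3$ and $W=L^4_{t,x}$. In this case we replace \eqref{DefE} by
\[
\cE:=N^{2(1-s)}=N^{1-2\gamma},\qquad\gamma:=s-\tfrac12 .
\]
By \eqref{Sum}, $E(v(0))\le\cE$ for large $N$. Let $L\ge32$ be a dyadic constant, which is chosen in Section \ref{SecLong} and depends only on $s$, and put $N_0:=N/L$. In the treatment of this case, constants may depend on $s$, $L$ and $\|u[0]\|_{\cH^s}$, but not on $N$ or $J$.

Fix a radial function $\phi$ of frequency at most $\frac1{100}$, with $\int\phi=1$ and $\phi(x)\sim\langle x\rangle^{-4}$. For example, convolve $\langle x\rangle^{-4}$ with the square of a real radial Schwartz function of frequency at most $\frac1{200}$, and normalize. Put
\begin{gather*}
\phi_0(x):=N_0^3\phi(N_0x),\qquad\chi(\tau):=\int_{x_1<\tau}\phi_0\,dx,\qquad V:=\big(|v|+N^{-1}|\partial_tv|\big)*\phi_0,\\
u_\lo:=P_{\le N/32}u,\qquad u_\hi:=P_{>N/32}u .
\end{gather*}
For $\omega\in S^2$ let $\nabla^\perp$ be the gradient in the directions orthogonal to $\omega$, and let $\partial_+:=\partial_t+\omega\cdot\nabla$. The smoothed flux is
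\[
\Phi(J):=\sup_{\omega\in S^2,\,\tau\in\R}\int_J\int_{\R^3}\chi'(t-x\cdot\omega-\tau)\big(|v|^2+|\nabla^\perp v|^2+|\partial_+v|^2\big)\,dx\,dt .
\]
The bootstrap hypothesis is
\begin{equation}\label{Boot2}
\sup_JE(v)\le2\cE,\qquad\Phi(J)\le6\cE,\qquad\|u_\hi\|_{L^4_{t,x}(J)}\le N^{-\frac{3\gamma}4}.
\end{equation}

\begin{prop}[\textbf{``Long time estimate''}]\label{Long}
If $N$ is large and \eqref{Boot2} holds, then on $J$
\[
\|u\|_{L^4_{t,x}}\lesssim N^{6(A+1)},\qquad\|\vec u_\hi\|_{L^4_{t,x}}\lesssim N^{-\gamma},\qquad\|V\vec u_\hi\|_{L^2_{t,x}}\lesssim N^{-2\gamma}\sqrt{\log N}.
\]
\end{prop}

\begin{prop}[\textbf{``Almost conservation of energy and flux''}]\label{Acl}
Under the same assumptions,
\[
\sup_JE(v)\le\cE+O(\cE N^{-2\gamma}\log N),\qquad\Phi(J)\le4\cE+O(\cE N^{-2\gamma}\log N).
\]
\end{prop}

The three quantities in \eqref{Boot2} are continuous in $T$; for $\Phi$ this is because $\chi'$ is bounded. The inequalities are strict at $T=0$, and for large $N$ the two propositions improve each of them. Thus \eqref{Boot2} holds for all $T<T_+$, and the first bound of Proposition \ref{Long} proves (b). \qed

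\section{Proof of ``High frequency bound''}

Write $F(u)-F(v)=Q_1+Q_2$, where $Q_1$ is the restriction to the set $\{|w|\le|v|\}$. Then $|Q_1|\lesssim|v|^{p-1}|w|$ and $|Q_2|\lesssim|w|^p$, and both are radial if $u$ is. We have
\[
\cL w=-P_{>N}\big(F(v)+Q_1+Q_2\big),\qquad h=P_{>N}F(v)-P_{\le N}(Q_1+Q_2).
\]
For $\alpha\in\{s_c,\sigma\}$ let $Z_\alpha:=\|w\|_{L^\infty H^\alpha(J)}+\|w\|_{W_\alpha(J)}$, which is finite. By \eqref{Boot1} and \eqref{Holder},
\begin{align}
\|P_{>N}F(v)\|_{L^1L^2}&\lesssim N^{-1}\||v|^{p-1}\nabla v\|_{L^1L^2}\lesssim\eta\cE^{\frac12},\label{H1}\\
\|Q_1\|_{L^1L^2}&\lesssim\eta N\|w\|_{L^\infty L^2}\lesssim\eta N^{1-\alpha}Z_\alpha,\label{H2}\\
\|Q_2\|_{\cN_\alpha}&\lesssim\|w\|_W^{p-1}Z_\alpha .\notag
\end{align}
Since $\|P_{>N}f\|_{H^{\alpha-1}}\lesssim N^{\alpha-1}\|f\|_{L^2}$, it follows from \eqref{Transfer} that every Strichartz norm of $w$ at regularity $\alpha$ is $O(B_\alpha)$, where
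\[
B_\alpha:=\|w[0]\|_{\cH^\alpha}+\eta N^{\alpha-1}\cE^{\frac12}+\big(\eta+\|w\|_W^{p-1}\big)Z_\alpha .
\]

First take $\alpha=s_c$. Then $Z_{s_c}+\|w\|_W\lesssim B_{s_c}$, also on initial subintervals of $J$. By \eqref{Data} and a continuity argument, $Z_{s_c}+\|w\|_W\lesssim\eta$.

Next take $\alpha=\sigma$. The last term of $B_\sigma$ can now be absorbed, so $Z_\sigma\lesssim B_\sigma\lesssim N^{\sigma-1}\cE^{\frac12}$ by \eqref{DefE}. By Proposition \ref{Str}(i) or (iii), $\|P_Mw\|_{L^pL^\rho}\lesssim M^{\sigma_\rho-\sigma}B_\sigma$. Summing over $M\ge N$ gives $\|w\|_{L^pL^\rho}\lesssim N^{\sigma_\rho-1}\cE^{\frac12}$. By Bernstein's inequality and \eqref{Data},
\[
\|P_{\le N}Q_2\|_{L^1L^2}\lesssim N^{\frac{3p}\rho-\frac32}\|w\|_{L^pL^\rho}^p\lesssim N^{-\frac{5-p}2}\cE^{\frac p2}\le\eta^{p-1}\cE^{\frac12}.
\]
Together with \eqref{H1} and \eqref{H2} for $\alpha=\sigma$, this gives $\|h\|_{L^1L^2}\lesssim\eta\cE^{\frac12}$. \qed

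\section{Proof of ``Radial decay estimate''}

Fix $x_0\in\R^3$. Put $\varrho:=|x-x_0|$ and $\mathcal Av:=\partial_\varrho v+v/\varrho$. The Morawetz identity \cite{Mo,MS} reads
\begin{multline*}
-\frac d{dt}\int\partial_tv\cdot\mathcal Av\,dx=2\pi|v(t,x_0)|^2+\int\frac{|\nabla v|^2-|\partial_\varrho v|^2}{\varrho}\,dx\\
+(p-1)\int\frac{G(v)}{\varrho}\,dx-\int h\cdot\mathcal Av\,dx .
\end{multline*}
By Hardy's inequality $\|\mathcal Av\|_{L^2}\lesssim\cE^{\frac12}$. Hence, uniformly in $x_0$,
\begin{equation}\label{Mor}
\int_J|v(t,x_0)|^2\,dt+\int_J\int\frac{|\nabla v|^2-|\partial_\varrho v|^2}{\varrho}\,dx\,dt\lesssim\cE .
\end{equation}

Let $|x_0|=R$ and $R\le r=|x|\le2R$. Then $\varrho\le3R$, and since $v$ is radial,
\[
|\nabla v|^2-|\partial_\varrho v|^2=|\partial_rv|^2\frac{|x\times x_0|^2}{r^2\varrho^2}\ge\frac19|\partial_rv|^2\sin^2\angle(x,x_0).
\]
Integrating in the angle, we deduce from \eqref{Mor} that
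\begin{equation}\label{Shell}
\int_J\sup_{R\le r\le2R}|v|^2\,dt\lesssim\int_J\Big(|v(t,x_0)|^2+R\int_R^{2R}|\partial_rv|^2\,dr\Big)dt\lesssim\cE .
\end{equation}

It remains to discard all but $O(\log N)$ of the dyadic shells. Since $\|\nabla v\|_{L^\infty}\lesssim N\|v\|_{L^\infty}$, we have $\|v\|_{L^\infty}\le2\sup_{r\ge c/N}|v|$ for a small constant $c$.

For large $r$, note that \eqref{Disp} and interpolation give an $L^{8/7}\to L^8$ bound $N^{\frac94}\langle t\rangle^{-\frac98}$, which is integrable in time. A $TT^*$ argument yields
\[
\|P_{\le2N}e^{\pm it\D}f\|_{L^2L^8}\lesssim N^{\frac98}\|f\|_{L^2}.
\]
The estimate \eqref{Crude} holds under the present hypotheses, so $\|v\|_{L^2L^8}\lesssim N^{\frac{17}8}\cE^{\frac12}$. Integrating $\partial_r|v|^8$ from $r$ to infinity gives
\[
|v(t,r)|^8\lesssim r^{-2}\|v\|_{L^8}^7\|\nabla v\|_{L^8}\lesssim Nr^{-2}\|v\|_{L^8}^8 .
\]
Therefore $\int_J\sup_{r\ge N^9}|v|^2\,dt\lesssim\cE$. Summing \eqref{Shell} over the shells between $c/N$ and $N^9$ finishes the proof. \qed

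\section{Proof of ``Polynomial bound''}

In this section $h:=\cL v+F(v)$, and $C$ denotes constants that depend only on $p$. Since $\cE\ge2$, such constants can be absorbed in powers of $\cE$. Put
\[
\|f\|_*:=\sup_{y\in\R^3}\|f\|_{L^2(|x-y|\le1)} .
\]

\begin{lem}\label{Gap}
Let $0<a\le1\le T_1$. Every interval $I\subset J$ of length $(\cE T_1/a)^C$ contains an interval of length $T_1$ on which $\|v(t)\|_*\le a$.
\end{lem}

\begin{proof}
Suppose that $I$ has length $T\ge100T_1$ and contains no such interval. We show that $T$ is bounded by a power of $\cE T_1/a$.

Put $R:=T^{\frac13}$. Let $\zeta\ge0$ be smooth, supported in $[-3,3]^2$ and equal to $1$ on $[-2,2]^2$. Let $I'$ be the set of times in $I$ at distance at least $3R$ from its endpoints. For $t\in I'$ and $y\in\R$ define
\[
[f](t,y):=R^{-2}\int_\R\int_{\R^3}\zeta\Big(\frac{t-t'}R,\frac{y-x_1}R\Big)f(t',x)\,dx\,dt' .
\]
Introduce the densities
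\begin{gather*}
\ell:=\tfrac12\big(|\partial_tv|^2-|\nabla v|^2-|v|^2\big)-G(v),\qquad d:=|\partial_2v|^2+|\partial_3v|^2+|v|^2+2G(v),\\
e:=|\partial_tv|^2-\ell,\qquad j:=-\partial_tv\cdot\partial_1v,\qquad\kappa:=|\partial_1v|^2+\ell .
\end{gather*}
Multiplying the equation by $\partial_tv$, $\partial_1v$ and $v$, and averaging, we get
\begin{gather}
\partial_t[e]+\partial_y[j]=[\partial_tv\cdot h],\qquad\partial_t[j]+\partial_y[\kappa]=-[\partial_1v\cdot h],\label{Cons}\\
[\ell]=\tfrac{p-1}2[G(v)]+\tfrac14(\partial_t^2-\partial_y^2)[|v|^2]-\tfrac12[v\cdot h].\label{Virial}
\end{gather}
The functional
\[
\mathcal M(t):=\iint_{y<y'}\big([e](t,y)[j](t,y')-[j](t,y)[e](t,y')\big)\,dy\,dy'
\]
is $O(\cE^2)$. By \eqref{Cons}, its derivative is $2\int([e][\kappa]-[j]^2)\,dy$ plus an error. The time integral of the error is $O(\cE^{\frac32}\|h\|_{L^1L^2})=O(\cE^2)$.

By Cauchy-Schwarz, $[j]^2\le[|\partial_tv|^2][|\partial_1v|^2]$. Also $|\partial_tv|^2-|\partial_1v|^2=2\ell+d$. Hence
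\[
[e][\kappa]-[j]^2\ge[\ell]\big([\ell]+[d]\big)\ge[\ell][d].
\]
Now insert \eqref{Virial} and use $0\le2[G(v)]\le[d]\lesssim\cE/R$. The last two terms of \eqref{Virial} have $L^1(I'\times\R)$ norms $O(\cE TR^{-2})$ and $O(\cE)$. We conclude that
\begin{equation}\label{Inter}
\int_{I'}\int_\R[G(v)]^2\,dy\,dt\lesssim\cE^2+\frac\cE R\Big(\frac{\cE T}{R^2}+\cE\Big)\lesssim\cE^2 .
\end{equation}

By assumption, the middle third of $I$ contains $n\gtrsim T/T_1$ times $t_k$, separated by at least $1$, with $\|v(t_k)\|_{L^2(|x-y_k|\le1)}>a$ for some $y_k$. The cylinders
\[
\Omega_k:=\big\{|t-t_k|\le\tfrac18a\cE^{-\frac12},\ |x-y_k|\le1\big\}
\]
are disjoint. Since $\|\partial_tv\|_{L^2}\le\sqrt{2\cE}$, the $L^2$ norm of $v$ on each time slice of $\Omega_k$ is at least $a/2$. By H\"older's inequality,
\[
\iint_{\Omega_k}G(v)\gtrsim b:=a^{p+2}\cE^{-\frac12}.
\]
So $[1_{\Omega_k}G(v)]\gtrsim bR^{-2}$ on a square of side $2R$ contained in $I'\times\R$. As $[G(v)]^2\ge\sum_k[1_{\Omega_k}G(v)]^2$, we get $nb^2R^{-2}\lesssim\cE^2$ from \eqref{Inter}. That is, $T^{\frac13}\lesssim T_1\cE^2b^{-2}$.
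\end{proof}

Let $X:=L^pL^{2p}$. For $I\subset J$ and every energy admissible pair, \eqref{Transfer} gives
\begin{equation}\label{SX}
\|v\|_{L^qL^r(I)}\lesssim\cE^{\frac12}+\|v\|_{X(I)}^p .
\end{equation}
It therefore suffices to show that $\|v\|_{X(J)}\le\cE^C$. We need two preliminary estimates.

The point $(\frac1p,\frac1{2p})$ lies in the interior of the energy admissible region. So for small $\theta>0$ there is an energy admissible pair $(q,r)$ with $\frac1p=\frac{1-\theta}q$ and $\frac1{2p}=\frac{1-\theta}r+\frac\theta4$. Fix it, and put $S:=L^qL^r\cap L^\infty H^1$. Summing the Gagliardo-Nirenberg inequality over unit cubes gives $\|f\|_{L^4}^4\lesssim\|f\|_*\|f\|_{H^1}^3$. Hence
\begin{equation}\label{Interp}
\|f\|_{X(I)}\lesssim\|f\|_{S(I)}^{1-\frac\theta4}\,\sup_{t\in I}\|f(t)\|_*^{\frac\theta4}.
\end{equation}

Next, use \eqref{SX} for the pair $(q_0,2p)$ with $\frac1{q_0}=\frac12-\frac3{2p}$, and H\"older's inequality in time. This gives $\|v\|_{X(I)}\lesssim|I|^{\frac{5-p}{2p}}(\cE^{\frac12}+\|v\|_{X(I)}^p)$. By continuity, $\|v\|_{X(I)}\le1$ when $|I|\le\cE^{-C}$. Thus for all $I\subset J$,
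\begin{equation}\label{Short}
\|v\|_{X(I)}^p+\|v\|_{S(I)}\le\cE^C(1+|I|).
\end{equation}

Assume that $J$ starts at $0$. Let $z$ solve $\cL z=h$ with $z[0]=v[0]$, so that $\|z\|_{X(J)}\lesssim\cE^{\frac12}$. Given a small constant $\delta$, divide $J$ into $O(\cE^{\frac p2})$ intervals $I$ with $\|z\|_{X(I)}\le\delta$. Let $T_1$ and $a^{-1}$ be powers of $\cE$, to be chosen in this order, and let $T$ be the length given by Lemma \ref{Gap}.

If $|I|\le T$, then \eqref{Short} bounds $\|v\|_{X(I)}$ by $\cE^C$. Otherwise the initial segment of $I$ of length $T$ contains an interval $[t_0,t_1]$ of length $T_1$ on which $\|v\|_*\le a$. For $t\ge t_0$ write $v=z+v_1+v_2$, where $v_1$ and $v_2$ are the Duhamel integrals of $-F(v)$ over $[0,t_0]$ and $[t_0,t]$.

The function $v_1$ is a free solution with $v_1[t_0]=v[t_0]-z[t_0]$. Hence $\|v_1\|_S\lesssim\cE^{\frac12}$. Moreover $\|F(v)\|_{L^1_x}\lesssim\cE$, because $|v|^p\le|v|^2+|v|^{p+1}$. For $t\ge t_1$, \eqref{Disp} with $M\sim T_1^{1/8}$ gives
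\[
\|v_1(t)\|_*\lesssim\|P_{\le M}v_1(t)\|_{L^\infty}+M^{-1}\|v_1(t)\|_{H^1}\lesssim M^3\cE T_1^{-\frac12}+M^{-1}\cE^{\frac12}\lesssim\cE T_1^{-\frac18}.
\]
By \eqref{Interp} we can choose $T_1$ so that $\|v_1\|_{X([t_1,\infty))}\le\delta$. By \eqref{Interp} and \eqref{Short} we can then choose $a$ so that $\|v\|_{X([t_0,t_1])}\le\delta$. For $t\in I$ with $t\ge t_1$, the Strichartz estimate for $v_2$ gives
\[
\|v\|_{X([t_1,t])}\le2\delta+C\delta^p+C\|v\|_{X([t_1,t])}^p .
\]
By continuity, $\|v\|_{X([t_1,t])}\le4\delta$. The part of $I$ before $t_1$ has length at most $T$ and is covered by \eqref{Short}. So $\|v\|_{X(I)}\le\cE^C$ in this case too, and we sum over $I$. \qed

\section{A null plane estimate}

For a function $V$ on $J\times\R^3$, where $J=[0,T]$, let
\[
\|V\|_{\cF}^2:=\sup_{\omega\in S^2,\,\tau\in\R}\int_J\big\|V(t,(t-\tau)\omega+\cdot\,)\big\|_{H^1(\omega^\perp)}^2\,dt .
\]
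This norm measures $V$ on the null planes $t-x\cdot\omega=\tau$.

\begin{prop}[\textbf{``Null plane estimate''}]\label{Null}
Let $M$ be large. Let $V\in L^\infty L^2(J)$ be real, of frequency at most $M/8$, with $\|V\|_\cF\le\Gamma$. Put $\Gamma_M:=\Gamma\sqrt{\log M}$ and
\[
\|z\|_M:=\|P_M\vec z\|_{L^\infty L^2}+M^{-\frac12}\|P_M\vec z\|_{L^4_{t,x}}+\Gamma_M^{-1}\|VP_M\vec z\|_{L^2_{t,x}} .
\]
If $P_M\cL z=P_M(Vg+Q)$ on $J$ and $0<\sigma\le1$, then
\begin{equation}\label{NullEst}
\|z\|_M\lesssim\|P_M\vec z(0)\|_{L^2}+M^{-1}\Gamma_M\|g\|_{L^2_{t,x}}+M^{-\sigma}\|P_MQ\|_{\cN_\sigma}.
\end{equation}
\end{prop}

\begin{proof}
Let $m$ be any symbol supported in $M/4\le|\xi|\le4M$ with $|\partial^\alpha m|\lesssim M^{-|\alpha|}$. We claim that for every measurable $\vartheta$ with $|\vartheta|\le1$,
\begin{multline}\label{Form}
\Big|\int_J\int_J\vartheta(t,t')\big\langle e^{\pm i(t-t')\D}m(D)(Vg)(t'),(V\tilde g)(t)\big\rangle\,dt'\,dt\Big|\\
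\lesssim\Gamma_M^2\|g\|_{L^2_{t,x}}\|\tilde g\|_{L^2_{t,x}} .
\end{multline}

Assume this for the moment. With $\vartheta=1$, a $TT^*$ argument gives
\begin{gather*}
\|Ve^{\pm it\D}m(D)f\|_{L^2_{t,x}}\lesssim\Gamma_M\|f\|_{L^2},\\
\Big\|\int_Je^{\mp it\D}m(D)(Vg)\,dt\Big\|_{L^2}\lesssim\Gamma_M\|g\|_{L^2_{t,x}} .
\end{gather*}
The first estimate and Proposition \ref{Str} handle the data and $Q$. The Duhamel integral of $Vg$ carries a factor $\D^{-1}\sim M^{-1}$. Its $L^\infty L^2$ norm is controlled by the second estimate. So is its $L^4_{t,x}$ norm, by Proposition \ref{Str}(i) and the Christ-Kiselev lemma \cite{CK}, since $2<4$. Its weighted norm is controlled by \eqref{Form} with $\vartheta=1_{t'<t}$. This proves \eqref{NullEst}.

We prove \eqref{Form} with the minus sign; the other sign follows by conjugation. Because of the frequency support of $V$, we may assume that $g$ and $\tilde g$ have frequencies in $M/8\le|\xi|\le5M$. Take a maximal $M^{-1}$-separated set $\{\omega_\nu\}\subset S^2$ and a smooth partition of unity adapted to the caps of radius $2/M$ about these points. This splits $m=\sum_\nu m_\nu$. Let $\mathcal K_\nu(t,x)$ be the kernel of $e^{-it\D}m_\nu(D)$.

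\emph{The kernel.} We show that
\begin{equation}\label{Kernel}
|\mathcal K_\nu(t,x)|\lesssim M\langle M(t-x\cdot\omega_\nu)\rangle^{-\frac32}.
\end{equation}
Rotate so that $\omega_\nu=e_1$, and write $\xi=(M\lambda,\xi')$. Then $m_\nu(M\lambda,\xi')$ is supported in $\lambda\sim1$, $|\xi'|\le8$, and has uniformly bounded derivatives in $(\lambda,\xi')$. We have
\[
\mathcal K_\nu(t,x)=cM\iint e^{i\left(x'\cdot\xi'-M(t-x_1)\lambda-\frac tM\Psi\right)}m_\nu(M\lambda,\xi')\,d\lambda\,d\xi',
\]
where
\[
\Psi:=M(\langle\xi\rangle-\xi_1)=\frac{1+|\xi'|^2}{\lambda+\sqrt{\lambda^2+M^{-2}(1+|\xi'|^2)}} .
\]
As $M\to\infty$, $\Psi$ converges smoothly to $(1+|\xi'|^2)/(2\lambda)$, whose Hessian has determinant $\lambda^{-5}$. Stationary phase gives $|\mathcal K_\nu|\lesssim M\langle t/M\rangle^{-\frac32}$ uniformly in $x$. This implies \eqref{Kernel} when $M|t-x_1|\lesssim1+|t|/M$. In the remaining region we integrate by parts twice in $\lambda$.

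\emph{One cap.} Let $\nabla_\nu^\perp$ be the gradient along $\omega_\nu^\perp$. Let $\Pi_\nu$ be a fixed smooth compactly supported multiplier in these two variables, with symbol $1$ on $|\xi'|\le8$. Then $m_\nu(D)=\Pi_\nu m_\nu(D)\Pi_\nu$. Put
\[
b_\nu(\tau):=\int_J\int_{\omega_\nu^\perp}\big|\Pi_\nu(Vg)(t,(t-\tau)\omega_\nu+y)\big|\,dy\,dt,
\]
and define $\tilde b_\nu$ in the same way from $\tilde g$. By \eqref{Kernel} and Young's inequality, the contribution of $m_\nu$ to \eqref{Form} is at most a constant times
\[
\iint M\langle M(\tau-\tau')\rangle^{-\frac32}b_\nu(\tau')\tilde b_\nu(\tau)\,d\tau'\,d\tau\lesssim\|b_\nu\|_{L^2}\|\tilde b_\nu\|_{L^2}.
\]
On $\R^2$ we have $\|f_1\Pi_\nu f_0\|_{H^1}\lesssim\|f_1\|_{H^1}\|f_0\|_{L^\infty}$. By duality,
\[
\|\Pi_\nu(f_1f_2)\|_{L^1(\R^2)}\lesssim\|f_1\|_{H^1(\R^2)}\|f_2\|_{H^{-1}(\R^2)} .
\]
Apply this for each $(t,\tau)$, use Cauchy-Schwarz in $t$, and integrate in $\tau$. We obtain
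\[
\|b_\nu\|_{L^2}\lesssim\Gamma\,\|\langle\nabla_\nu^\perp\rangle^{-1}g\|_{L^2_{t,x}} .
\]

\emph{Summation.} If $|\xi|\sim M$ and $R\ge1$, there are $O(R^2)$ indices $\nu$ with $|\xi\times\omega_\nu|\le R$. Hence $\sum_\nu\langle\xi\times\omega_\nu\rangle^{-2}\lesssim\log M$. By Plancherel's theorem, $\sum_\nu\|b_\nu\|_{L^2}^2\lesssim\Gamma_M^2\|g\|_{L^2_{t,x}}^2$, and likewise for $\tilde b_\nu$. Cauchy-Schwarz in $\nu$ gives \eqref{Form}.
\end{proof}

\section{Proof of ``Long time estimate''}\label{SecLong}

We return to the notation of case (b) and assume \eqref{Boot2}. Recall that $u_\lo=P_{\le N/32}v$, $v-u_\lo=P_{\le N}u_\hi$ and $w=P_{>N}u_\hi$.

\subsection*{Step 1: the weight}
The function $V$ has frequency at most $N_0/100$. For $N_0\le M\le2N$ the kernel of $P_{\le M}$ is $O(\phi_0)$, and $P_{\le M}v=v$ for $M\ge2N$. Therefore
\begin{equation}\label{Dom}
|P_{\le M}v|+N^{-1}|P_{\le M}\partial_tv|\lesssim V\qquad(M\ge N_0).
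\end{equation}
Put $k_N(x):=N^3\langle Nx\rangle^{-8}$. From $\phi_0(x+y)\lesssim\langle N_0y\rangle^4\phi_0(x)$ we get the same inequality for $V$, and hence
\begin{equation}\label{Slow}
k_N*\phi_0\lesssim\phi_0,\qquad\|V(k_N*|f|)\|_{L^2_x}\lesssim\|Vf\|_{L^2_x}.
\end{equation}

If $f$ has frequency at most $2N$, then $|\nabla f|\lesssim Nk_N*|f|$. Writing $\partial_tv=\partial_+v-\omega\cdot\nabla v$, we find
\[
N^{-1}\big(|\partial_tv|+|\nabla^\perp\partial_tv|\big)\lesssim k_N*\big(|v|+|\nabla^\perp v|+|\partial_+v|\big).
\]
Since $|\nabla^\perp|f||\le|\nabla^\perp f|$, \eqref{Slow} and Cauchy-Schwarz give
\[
V^2+|\nabla^\perp V|^2\lesssim\big(|v|^2+|\nabla^\perp v|^2+|\partial_+v|^2\big)*\phi_0 .
\]
The integral of $\phi_0$ over the plane $x\cdot\omega=\tau$ is $\chi'(\tau)$. So $\|V\|_\cF^2\lesssim\Phi(J)\lesssim\cE$. Proposition \ref{Null} thus applies to all $M\ge N_0$, with $\Gamma=C\cE^{\frac12}$.

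\subsection*{Step 2: a polynomial bound}
Let $B:=N^{A+1}$ and $Y:=L^4_{t,x}\cap L^3L^6$. Both pairs are energy admissible. Divide $J$ into at most $2B^{20}$ intervals $I$ with $\|u_\hi\|_{L^4_{t,x}(I)}\le B^{-5}$. Suppose that $\|v\|_{Y(I')}\le B$ on an initial segment $I'$ of such an interval. Since $P_{>N}F(u_\lo)=0$,
\[
h=P_{>N}\big(F(v)-F(u_\lo)\big)-P_{\le N}\big(F(u)-F(v)\big).
\]
It follows that $\|h\|_{L^{4/3}_{t,x}(I')}\lesssim B^{-3}$.

Let $y$ solve $\cL y=h$ with zero data at the left endpoint of $I'$. As $h$ has frequency at most $6N$, \eqref{Transfer} with $\sigma=\frac12$ gives
\[
\|y\|_{Y(I')}+\sup_{I'}\|y[t]\|_{\cH^1}\lesssim N^{\frac12}B^{-3}.
\]
The function $\tilde v:=v-y$ is regular and satisfies $\cL\tilde v+F(\tilde v)=F(\tilde v)-F(v)$. The right side is $O(N^{\frac12}B^{-1})$ in $L^1L^2(I')$, and $E(\tilde v)\lesssim\cE\ll N$. Proposition \ref{Poly}, with $N$ as the energy bound, gives $\|v\|_{Y(I')}\lesssim N^A$. For large $N$ this is less than $B/2$. By continuity, $\|v\|_{Y(I)}\le B$. Summing over $I$, we get
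\begin{equation}\label{L4}
\|u\|_{L^4_{t,x}(J)}\lesssim B^6=N^{6(A+1)} .
\end{equation}

\subsection*{Step 3: the recursion}
For $M\ge N_0$ put $Z(M):=\sup_{M'\ge M}(M')^s\|u\|_{M'}$. This is finite, by \eqref{NullEst} with $g=0$ and $Q=-F(u)\in\cN_s(J)$.

Let $M\ge16N_0$, and put $u_-:=P_{\le M/16}u$ and $u_+:=u-u_-$. Since $F$ is a cubic polynomial in $u$ and $\bar u$, we have $P_MF(u_-)=0$. By \eqref{Dom},
\[
|F(u)-F(u_-)|\lesssim(V^2+w_*^2)|u_+|,\qquad w_*:=|w|+|P_{\le M/16}w| .
\]
Hence $P_M\cL u=P_M(Vg+Q)$ with $|g|\lesssim V|u_+|$ and $|Q|\lesssim w_*^2|u_+|$. As $u_+=\sum_{M'\ge M/8}P_{M'}u$ and $s>\frac12$,
\[
\|g\|_{L^2_{t,x}}\lesssim\Gamma_MM^{-s}Z(M/8),\qquad\|Q\|_{L^{4/3}_{t,x}}\lesssim\|w\|_{L^4_{t,x}}^2M^{\frac12-s}Z(M/8).
\]
Now \eqref{NullEst} with $\sigma=\frac12$ gives
\[
M^s\|u\|_M\lesssim1+\big(M^{-1}\Gamma_M^2+\|w\|_{L^4_{t,x}}^2\big)Z(M/8).
\]
Here $M^{-1}\Gamma_M^2\lesssim N^{-2\gamma}\log N$, and $\|w\|_{L^4_{t,x}}^2\lesssim N^{-\frac{3\gamma}2}$ by \eqref{Boot2}. So for large $N$,
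\begin{equation}\label{Rec}
Z(M)\le C+N^{-\gamma}Z(M/8)\qquad(M\ge16N_0).
\end{equation}

For $N_0\le M\le N$, \eqref{NullEst} with $g=0$ and \eqref{L4} give
\[
M^s\|u\|_M\lesssim1+N^{\frac12}\|u\|_{L^4_{t,x}}^3\lesssim N^{A_1},\qquad A_1:=18A+19 .
\]
Combining this with \eqref{Rec} at $M=N$, we get $Z(N_0)\le CN^{A_1}+N^{-\gamma}Z(N_0)$. Hence $Z(N_0)\lesssim N^{A_1}$.

The exponent $A_1$ does not depend on $L$. Fix an integer $n\ge A_1/\gamma$ and choose $L:=32\cdot8^n$. Then \eqref{Rec} can be applied $n$ times starting from $M=N/16$, and
\[
Z(N/16)\le2C+N^{-n\gamma}Z(N_0)\lesssim1 .
\]
Finally, $u_\hi=\sum_{M\ge N/16}P_Mu$. Therefore
\[
\|\vec u_\hi\|_{L^4_{t,x}}\lesssim N^{\frac12-s}=N^{-\gamma},\qquad\|V\vec u_\hi\|_{L^2_{t,x}}\lesssim\Gamma_NN^{-s}\lesssim N^{-2\gamma}\sqrt{\log N}.
\]
This completes the proof. \qed

\section{Proof of ``Almost conservation of energy and flux''}

Let $e$ be the energy density of $v$, so that $\partial_te-\operatorname{div}(\partial_tv\cdot\nabla v)=\partial_tv\cdot h$. Let $\chi_*$ be either the constant $1$ or the function $\chi(t-x\cdot\omega-\tau)$. In both cases $0\le\chi_*\le1$, and $\chi_*$ has frequency at most $N/100$. With $\psi:=\chi_*\partial_tv$ we have
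\[
\frac d{dt}\int\chi_*e\,dx=\int\partial_t\chi_*\Big(\tfrac12|\partial_+v|^2+\tfrac12|\nabla^\perp v|^2+\tfrac12|v|^2+G(v)\Big)dx+\int\psi\cdot h\,dx .
\]
The first choice of $\chi_*$ controls $E(v)$ and the second controls $\Phi$. It therefore suffices to prove that
\begin{equation}\label{Err}
\int_J\Big|\int\psi\cdot h\,dx\Big|\,dt\lesssim N^{1-4\gamma}\log N=\cE N^{-2\gamma}\log N .
\end{equation}

Split $\psi=\psi_\lo+\psi_\hi$ with $\psi_\lo:=\chi_*P_{\le N/4}\partial_tv$. We record the Fourier supports:
\begin{itemize}
\item $\psi_\lo$ is supported in $|\xi|\le0.51N$, so that $P_{\le N}\psi_\lo=\psi_\lo$;
\item $\psi_\hi$ is supported in $|\xi|\ge0.24N$;
\item $F(u_\lo)$ is supported in $|\xi|\le3N/16$;
\item $F'(u_\lo)w=2|u_\lo|^2w+u_\lo^2\bar w$ is supported in $|\xi|\ge7N/8$.
\end{itemize}
By orthogonality,
\begin{align*}
\int\psi\cdot h\,dx={}&\int\psi_\hi\cdot\big(F(v)-F(u_\lo)\big)\,dx-\int P_{\le N}\psi_\hi\cdot\big(F(u)-F(u_\lo)\big)\,dx\\
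&-\int\psi_\lo\cdot\big(F(u)-F(v)-F'(u_\lo)w\big)\,dx .
\end{align*}
Put
\[
z:=|w|+|v-u_\lo|+N^{-1}\big(|\psi_\hi|+|P_{\le N}\psi_\hi|\big).
\]
By \eqref{Dom}, $|u_\lo|+N^{-1}|\psi_\lo|\lesssim V$. So each of the three integrands is $O(N(V+z)^2z^2)$.

The functions that make up $z$ are obtained from $\vec u_\hi$ by subtraction, by multiplication by $\chi_*$ and by convolution with kernels that are $O(k_N)$. For instance,
\[
N^{-1}\psi_\hi=\chi_*\big(N^{-1}\D P_{>N/4}P_{\le N}\big)\D^{-1}\partial_tu_\hi .
\]
By \eqref{Slow} and Proposition \ref{Long}, the left side of \eqref{Err} is at most a constant times
\[
N\big(\|Vz\|_{L^2_{t,x}}^2+\|z\|_{L^4_{t,x}}^4\big)\lesssim N\big(\|V\vec u_\hi\|_{L^2_{t,x}}^2+\|\vec u_\hi\|_{L^4_{t,x}}^4\big)\lesssim N^{1-4\gamma}\log N .
\]
This proves \eqref{Err}. \qed

\section{Proof of Corollary \ref{Wave}}

Write the wave equation as $\cL u+F(u)=u$. On bounded time intervals the new term is harmless in Proposition \ref{Local}, since it lies in $L^1H^{s-1}$. It suffices to show that $T_+>\frac1{10}$ for all data, because this can be iterated. We repeat the proof of case (b) for $T\le\frac1{10}$, $T<T_+$. There are three changes.
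\begin{itemize}
\item Step 2 of Section \ref{SecLong} is not needed, because $\|v\|_{L^4_{t,x}(J)}^4\le4T\sup_JE(v)$.
\item In Step 3 there is an additional forcing term $P_Mu$. By \eqref{NullEst} with $\sigma=1$ it contributes $O(M^{-1}\|u\|_M)$, which is absorbed by the left side.
\item Now $\cL v+F(v)=h+v$. This adds at most $\int_J\int|\partial_tv||v|\le T\sup_JE(v)\le\cE/5$ to \eqref{Err}. Hence $\sup_JE(v)\le\frac65\cE+o(\cE)$ and $\Phi(J)\le\frac{22}5\cE+o(\cE)$, which still improves \eqref{Boot2}.
\end{itemize}
Thus $\|u\|_{L^4_{t,x}}$ is finite on $[0,\min(T_+,\frac1{10}))$, and so $T_+>\frac1{10}$. \qed

\section{Linear estimates, local theory and optimality}\label{SecLin}

\subsection{Proof of Proposition \ref{Str}}
Part (i) is \cite[Proposition 2]{Roy}. On the line $\frac2q+\frac3r=\frac32$ the estimate holds with $\sigma=\frac52(\frac12-\frac1r)<1$; see \cite{GV,MNO}. Together with (i) on the line $\frac1q+\frac3r=\frac12$ and H\"older's inequality, this gives (ii).

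For (iii), write the radial solution as
\[
z(t,x)=c\int_0^\infty e^{\pm it\langle\lambda\rangle}\frac{\sin(\lambda|x|)}{\lambda|x|}\hat f(\lambda)\lambda^2\,d\lambda .
\]
On the support of $\hat f$ the map $\lambda\mapsto\langle\lambda\rangle$ has derivative $\sim1$. The Hausdorff-Young inequality in $t$ gives
\[
\|z(\cdot,x)\|_{L^q_t}\lesssim\langle Mx\rangle^{-1}M^{\frac32-\frac1q}\|f\|_{L^2},\qquad q\ge2 .
\]
Hence $\|z\|_{L^q_{t,x}}\lesssim M^{\frac32-\frac4q}\|f\|_{L^2}$ for $q>3$. The point $(\frac1p,\frac3{4p})$ lies in the interior of the triangle with vertices $(0,0)$, $(\frac12,0)$ and $(\frac13,\frac13)$. So (iii) follows by interpolation with (i).

Finally, $\cN_\sigma$ is dual to $W_{1-\sigma}$. Thus (i) gives $\|\int e^{\mp it\D}\D^{-1}Q\,dt\|_{H^\sigma}\lesssim\|Q\|_{\cN_\sigma}$. Since $\frac2{1+\sigma}<2\le q$, the Christ-Kiselev lemma \cite{CK} yields \eqref{Transfer} for $Q$. Minkowski's inequality yields it for $Q'$. \qed

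\subsection{Proof of Proposition \ref{Local}}
The spaces $W$ and $W_\sigma$ satisfy Proposition \ref{Str}(i) at regularities $s_c$ and $\sigma$. By \eqref{Holder},
\[
\|F(u)-F(\tilde u)\|_{\cN_\sigma}\lesssim\big(\|u\|_W+\|\tilde u\|_W\big)^{p-1}\|u-\tilde u\|_{W_\sigma}.
\]
Hence the Duhamel map is a contraction on a small ball of $W\cap W_{s_c}$, on any interval where the free solution is small in this space. The same inequality propagates the $W_\sigma$ and $\cH^\sigma$ norms for $0<\sigma\le s$. It also gives uniqueness and continuous dependence.

If $\|u\|_{W([0,T_+))}<\infty$, divide $[0,T_+)$ into finitely many intervals on which this norm is small. We find that $u\in W_s$ and $F(u)\in\cN_s$ on $[0,T_+)$. So $K(-t)u[t]$ converges in $\cH^s$ as $t\to T_+$. This forces $T_+=\infty$ and gives scattering. \qed

\subsection{Proof of Remark \ref{Sharp}}
We use the ODE mechanism familiar from \cite{CCT}. Let $u_0:=a\varphi(\lambda x)$ and $u_1:=0$, with $a:=\varepsilon\lambda^{\frac32-s}$ and $\lambda$ large. Then $\|u[0]\|_{\cH^s}\lesssim\varepsilon$. By finite speed of propagation, in the cone $|x|\le\lambda^{-1}-t$ the solution equals the solution of $y''+y+F(y)=0$ with $y(0)=a$ and $y'(0)=0$.

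This function vanishes at a time $t_a\lesssim a^{-\frac{p-1}2}$, and there $|y'|\gtrsim a^{\frac{p+1}2}$. Since $s<s_c$, we have $\lambda^{-1}a^{\frac{p-1}2}\to\infty$ as $\lambda\to\infty$. In particular $t_a<\frac1{2\lambda}$ for large $\lambda$. Testing $\partial_tu(t_a)$ against $\varphi(4\lambda x)$ gives
\[
\|\partial_tu(t_a)\|_{H^{s-1}}\gtrsim a^{\frac{p+1}2}\lambda^{s-\frac52}=\varepsilon\lambda^{-1}a^{\frac{p-1}2},
\]
which tends to infinity with $\lambda$. \qed

\begin{thebibliography}{99}

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{On global well-posedness for defocusing cubic wave equation}, Int. Math. Res. Not. (2006).

\bibitem{BH} I. Bejenaru and S. Herr, \emph{The cubic Dirac equation: small initial data in $H^1(\R^3)$}, Comm. Math. Phys. 335 (2015).

\bibitem{Bo} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998).

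\bibitem{Br} P. Brenner, \emph{On space-time means and everywhere defined scattering operators for nonlinear Klein-Gordon equations}, Math. Z. 186 (1984).

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. 9 (2002).

\bibitem{D1} B. Dodson, \emph{Global well-posedness for the defocusing, cubic, nonlinear wave equation in three dimensions for radial initial data in $\dot H^s\times\dot H^{s-1}$, $s>\frac12$}, arXiv:1506.06239.

\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation}, arXiv:1809.08284.

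\bibitem{D3} B. Dodson, \emph{Global well-posedness for the radial, defocusing, nonlinear wave equation for $3<p<5$}, arXiv:1810.02879.

\bibitem{D4} B. Dodson, \emph{Spacetime integral bounds for the energy-critical nonlinear wave equation}, arXiv:2010.07771.

\bibitem{DM} B. Dodson and J. Murphy, \emph{A new proof of scattering below the ground state for the non-radial focusing NLS}, Math. Res. Lett. 25 (2018).

\bibitem{GP} I. Gallagher and F. Planchon, \emph{On global solutions to a defocusing semi-linear wave equation}, Rev. Mat. Iberoamericana 19 (2003).

\bibitem{GV} J. Ginibre and G. Velo, \emph{Time decay of finite energy solutions of the non linear Klein-Gordon and Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 43 (1985).

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, \emph{Global well-posedness for semi-linear wave equations}, Comm. Partial Differential Equations 25 (2000).

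\bibitem{KRT} S. Klainerman, I. Rodnianski and T. Tao, \emph{A physical space approach to wave equation bilinear estimates}, J. Anal. Math. 87 (2002).

\bibitem{KR} S. Kwon and T. Roy, \emph{Scattering of rough solutions of the nonlinear Klein-Gordon equations in 3D}, arXiv:1008.0094.

\bibitem{LS} H. Lindblad and C. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. 130 (1995).

\bibitem{MNO} S. Machihara, K. Nakanishi and T. Ozawa, \emph{Small global solutions and the nonrelativistic limit for the nonlinear Dirac equation}, Rev. Mat. Iberoamericana 19 (2003).

\bibitem{MZF} C. Miao, B. Zhang and D. Fang, \emph{Global well-posedness for the Klein-Gordon equation below the energy norm}, J. Partial Differential Equations 17 (2004).

\bibitem{Mo} C. Morawetz, \emph{Time decay for the nonlinear Klein-Gordon equation}, Proc. Roy. Soc. A 306 (1968).

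\bibitem{MS} C. Morawetz and W. Strauss, \emph{Decay and scattering of solutions of a nonlinear relativistic wave equation}, Comm. Pure Appl. Math. 25 (1972).

\bibitem{Na} K. Nakanishi, \emph{Remarks on the energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations}, Tohoku Math. J. 53 (2001).

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Roy} T. Roy, \emph{Introduction to scattering for radial 3D NLKG below energy norm}, arXiv:0809.3835.

\bibitem{Roy2} T. Roy, \emph{Adapted linear-nonlinear decomposition and global well-posedness for solutions to the defocusing cubic wave equation on $\R^3$}, Discrete Contin. Dyn. Syst. 24 (2009).

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.

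\bibitem{Ta} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001).

\bibitem{Xu} G. Xu, \emph{Sharp global well-posedness for the defocusing nonlinear wave equation outside a ball with radial data}, arXiv:2611.30302.

\end{thebibliography}

\end{document}
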